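\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hor}{\mathcal{H}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{H\"older stops at the Cauchy horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a weak null singularity of logarithmic strength cannot be
crossed by an extension whose metric is H\"older continuous, or continuous
with Christoffel symbols in $L^p_{\loc}$ for some $p>1$. No symmetry and no
field equation is imposed on the extension. The result applies to Luk's
vacuum singularities and to the Cauchy horizons of generic spherically
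symmetric charged black holes. The proof bounds the modulus of continuity of
the angular metric in double null coordinates by that of an arbitrary
continuous extension.
\end{abstract}

\maketitle

\section{Introduction}

The strong cosmic censorship conjecture asserts that the maximal globally
hyperbolic development of generic initial data for the Einstein equations
cannot be extended. Its truth depends on the regularity required of the
extension. The Schwarzschild spacetime has no extension with a continuous
metric \cite{Sbi18}. Inside charged or rotating black holes, however, the
metric extends continuously to a null boundary, the Cauchy horizon
\cite{Daf05,LO19a,DL25}. Derivatives of the metric are expected to blow up
there \cite{PI90}, and the boundary is then called a weak null singularity.
Such singularities were constructed in vacuum, without symmetry, by Luk
\cite{Luk18}. They are generic for the spherically symmetric
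Einstein--Maxwell--scalar field system by work of Luk and Oh
\cite{LO19a,LO19b}, and they have recently been shown to form inside rotating
black holes \cite{LS26,Gur26}.

The analysis of the field equations controls the metric in one particular
coordinate system. For vanishing cosmological constant, the metric typically
approaches its boundary values at a logarithmic rate in these coordinates. To
prove inextendibility one has to show that no other coordinates do better.
For Lipschitz continuous extensions this was achieved by Sbierski, first for
spherically symmetric singularities \cite{Sbi22} and then without symmetry
\cite{Sbi24}. The latter theorem applies to the spacetimes of
\cite{LS26,Gur26}.

Below Lipschitz regularity the geodesic equation no longer controls
velocities in the extension, and causality theory degenerates \cite{CG12}.
Inextendibility in $\mathcal C^0\cap W^{1,p}_{\loc}$ for $1<p<\infty$ is posed
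as an open problem in \cite{Sbi24}; the case $p=2$ is Christodoulou's version
of the conjecture \cite{Chr09}. Cameron and Sbierski \cite{CS26} treat all
$p>1$, provided that both the singularity and the extension are spherically
symmetric. For $p=2$, the preprint \cite{OAI26} proves inextendibility for a
residual set of two-ended vacuum data near Kerr. For H\"older continuous
extensions of weak null singularities we know of no earlier result with any
exponent below one. In this article we exclude all H\"older exponents and all
$p>1$, without symmetry assumptions.

\subsection{Statement of results}
Let $I$ be an open interval and let $S$ be a manifold of dimension
$n-1\geq1$. On $M=I\times(-1,0)\times S$ we consider a smooth metric in double
null form,
\begin{equation}\label{eq:metric}
g=-\Omega^2\,du\,dv+\gamma_{AB}\,(d\theta^A-b^A dv)(d\theta^B-b^B dv),
\end{equation}
with $\partial_u$ future directed. This is the gauge of \cite{DL25,Sbi24}. We
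attach to $M$ the boundary $\Hor=I\times\{0\}\times S$ and assume:
\begin{itemize}
\item[(A1)] $\Omega$ and $\gamma$ extend continuously to $M\cup\Hor$ as a
positive function and a positive definite form, and $b$ is bounded near every
point of $\Hor$.
\item[(A2)] The first derivatives of $\Omega,\gamma,b$ with respect to $u$ and
$\theta$ are bounded near every point of $\Hor$.
\end{itemize}
No bound on derivatives in $v$ is assumed. We call a point
$(u,0,\theta)\in\Hor$ \emph{rough} if there is no $\kappa>0$ such that
\[
\gamma(u,v,\theta)-\gamma(u,0,\theta)=O(|v|^\kappa)\qquad\text{as }v\to0 .
\]

An \emph{extension} is a smooth isometric embedding of $M$ as an open subset
of a manifold $\tilde M$ with a continuous Lorentzian metric $\tilde g$. An
\emph{exit curve} is a timelike $\mathcal C^1$-curve $c:[-1,0]\to\tilde M$ with
$c([-1,0))\subset M$ and $c(0)\notin M$. Every connected extension with
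$\tilde M\neq M$ contains an exit curve, and one speaks of a \emph{future
extension} if some exit curve is future directed in $M$, see
\cite{Sbi18,GL17}. We say that the extension \emph{crosses $\Hor$ at $x$} if
some exit curve converges in $M\cup\Hor$ to $x\in\Hor$.

\begin{thm}\label{thm:main}
Assume \textup{(A1)} and \textup{(A2)}, and let all points of an open dense
subset of $\Hor$ be rough. Then no extension with a locally H\"older
continuous metric crosses $\Hor$. The same holds for extensions of class
$\mathcal C^0\cap W^{s,p}_{\loc}$ with $0<s\leq1$ and $sp>1$. In particular, it
holds for $\mathcal C^0\cap W^{1,p}_{\loc}$ with any $p>1$.
\end{thm}

Roughness follows from the usual form of blow-up. Let
$K=\Omega^{-2}(\partial_v+b)$ be the geodesic generator of the null
hypersurfaces $\{u=\mathrm{const}\}$, and let $\chi$ be their second
fundamental form with respect to $K$.

\begin{prop}\label{prop:rough}
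Assume \textup{(A1)} and \textup{(A2)}. Suppose that, along the integral
curve of $K$ ending at $x\in\Hor$, we have $\Ric(K,K)\geq0$, and that
$|\chi|+\Ric(K,K)^{1/2}$ is not in $L^q(dv)$ near $x$ for any $q>1$. Then $x$
is rough.
\end{prop}

The H\"older case of Theorem \ref{thm:main} is a consequence of an estimate
which holds for every continuous extension.

\begin{thm}\label{thm:modulus}
Assume \textup{(A1)} and \textup{(A2)}. Let an extension cross $\Hor$ at
$(u,0,\theta)$ along an exit curve with endpoint $\tilde x$. Suppose that
$|\tilde g(y)-\tilde g(\tilde x)|\leq\omega(|y-\tilde x|)$ in some smooth chart
around $\tilde x$, with $\omega$ non-decreasing. Then, for some $C$ and all
small $|v|$,
\[
|\gamma(u,v,\theta)-\gamma(u,0,\theta)|\leq
C\big(\omega(|v|^{1/2})+|v|^{1/3}\big).
\]
\end{thm}

We apply these results to two classes of solutions. The facts about them that
we use are listed in Section \ref{sec:final}.

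\begin{cor}\label{cor:luk}
Let $M$ be one of the vacuum spacetimes with a bifurcate weak null singularity
constructed in \cite{Luk18}. Assume that on both initial null hypersurfaces
the norm of the shear is at least
$c_0(\theta)\,|\lambda|^{-1}|\log|\lambda||^{-k}$ near the singular value
$\lambda=0$ of the affine parameter, where $k>1$ and $c_0$ is continuous and
positive on a dense set. Then $M$ has no future extension in any of the
classes of Theorem \ref{thm:main}.
\end{cor}

\begin{cor}\label{cor:lo}
Consider the development of smooth, generic, two-ended spherically symmetric
data for the Einstein--Maxwell--scalar field system in the sense of
\cite{LO19a}. No extension in any of the classes of Theorem \ref{thm:main}
crosses either of the two Cauchy horizons, taken without their future end
spheres. If the data are sufficiently close to subextremal
Reissner--Nordstr\"om data, then the black hole interior has no future
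extension in these classes.
\end{cor}

For these spacetimes, Corollary \ref{cor:lo} removes the symmetry assumption
on the extension made in \cite{CS26}.

\subsection{Additional comments}
The first comment concerns the origin of the proof. Lange, Lytchak and
S\"amann \cite{LLS21}, building on \cite{CH70,LY06}, obtain the regularity of
maximal curves in a rough Lorentzian metric by freezing the metric and
comparing a curve with its chords. A quantitative triangle inequality turns
maximality into closeness to the chord, even near the light cone. We use this
idea across two coordinate systems. The time lines of a chart of $\tilde M$
are almost maximal at all small scales, simply because $\tilde g$ is
continuous. We compare them with their chords in the double null coordinates,
and find that they reach $\Hor$ with almost bounded velocity. This replaces
the geodesic equation, which is available for Lipschitz extensions. The
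passage from almost minimality to higher integrability is classical
\cite{GG84}; see \cite{Car09} for a related argument for Hamilton--Jacobi
equations. The other main ingredient is the rigidity estimate of Friesecke,
James and M\"uller \cite{FJM02}.

The second comment concerns optimality. If all coefficients in
\eqref{eq:metric} are continuous up to $\Hor$ and have integrable first
derivatives, their even reflections in $v$ define an extension of class
$\mathcal C^0\cap W^{1,1}_{\loc}$ which crosses $\Hor$. It belongs to
$W^{s,p}_{\loc}$ whenever $sp<1$. So the threshold in Theorem \ref{thm:main}
cannot be lowered. Theorem \ref{thm:modulus} loses only a constant factor for
logarithmic moduli: if $\gamma$ converges at the exact rate $|\log|v||^{-k}$,
then no extension crossing at that point has modulus $o(|\log\ell|^{-k})$. For
$\omega(\ell)=\ell^\alpha$, Proposition \ref{prop:estimate} gives every
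exponent below $\alpha/(1+\alpha)$. We do not expect this to be optimal. The
loss matters for the milder singularities expected with a positive
cosmological constant.

Thirdly, in \cite{Sbi24} an extension across $\Hor$ is one in which a timelike
geodesic approaching $\Hor$ acquires a limit point. In a Lipschitz extension
such a geodesic is an exit curve, because its velocity converges, cf.\
\cite[Section 3]{LLS21}. Below Lipschitz regularity the two notions differ, and
Theorem \ref{thm:main} would be false for limit points. Indeed, consider
\[
g=-du\,dv+(1-t)^2g_{S^2},\qquad t=1/\log|v|,\qquad |u|<1,
\]
for small $|v|$. All points of $\Hor$ are rough. Write $v=V(t)=-e^{1/t}$ and
$w=uV'(t)$. Then $M$ becomes the cusp $\{t<0,\ |w|<V'(t)\}$ in the metric
\[
-dw\,dt+H\,dt^2+(1-t)^2g_{S^2},\qquad H=\psi(w/V')\,w\,V''/V' .
\]
Here $\psi$ is a cutoff function equal to $1$ on $[-1,1]$, and we set $H=0$
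for $t\geq0$. The function $H$ is continuous, $|\nabla H|\leq Ct^{-2}$, and
its support has width $O(t^{-2}e^{1/t})$. So this metric is in
$W^{1,p}_{\loc}$ for all $p<\infty$, and every curve converging to a point of
$\Hor$ has a limit in it. But $\Hor$ has collapsed to a sphere, and no exit
curve fits into the tip of the cusp. Collapsing continuous extensions were
studied by Cameron and Sbierski \cite{CS25}. The distinction does not affect
the statements on future extensions in the two corollaries.

Finally, the rotating black hole interiors of \cite{DL25} have the form
\eqref{eq:metric} and satisfy (A1). The inverse polynomial tails expected on
the event horizon correspond to blow-up as in Proposition \ref{prop:rough}. We
do not verify (A2) or this lower bound for the solutions of
\cite{LS26,Gur26}. For rotating black holes our result is therefore
conditional on these two properties.

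\subsection{Structure of the text}
Section \ref{sec:not} sets up the two coordinate systems. In Sections
\ref{sec:chord} and \ref{sec:int} we compare the time lines of an extension
with their chords and bound their velocities in $L^q$. In Section
\ref{sec:collar} we deduce that an extension which crosses $\Hor$ at one point
crosses it on an open set. Theorem \ref{thm:modulus} is proved in Section
\ref{sec:rigid}. Section \ref{sec:sob} contains a lemma on Sobolev functions,
Section \ref{sec:rough} gives criteria for roughness, and Section
\ref{sec:corner} deals with the bifurcation surface. Theorem \ref{thm:main}
and the corollaries are proved in Section \ref{sec:final}.

\section{Notation and conventions}\label{sec:not}
Our signature is $(-,+,\dots,+)$, and manifolds are Hausdorff. Products of
one-forms are symmetric, so $du\,dv$ is the quadratic form
$\xi\mapsto du(\xi)\,dv(\xi)$. In coordinates, $|\cdot|$ denotes the Euclidean
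norm or the operator norm. We write $B_\rho$ for the open ball of radius
$\rho$ around $0\in\R^n$ and $[f]_A$ for the mean value of $f$ on $A$.
Constants $C$ may change from line to line. Both $u$ and $v$ have positive
derivative along future directed timelike curves of $M$.

In Sections \ref{sec:not}--\ref{sec:rigid} we assume (A1) and (A2) and fix an
extension which crosses $\Hor$ at $x$ along an exit curve $c$. After an affine
change of $u$ and a choice of coordinates $\theta$, we have $x=(0,0,0)$,
$\Omega(x)=1$ and $\gamma(x)=\mathrm{Id}$.

A $\mathcal C^1$-chart $X=(T,Y)\in\R\times\R^n$ of $\tilde M$, centered at
$c(0)$, is called \emph{adapted} if $c$ ends along the negative $T$-axis and
\[
\tilde g=-dT^2+|dY|^2+E,\qquad E(0)=0 .
\]
Adapted charts exist. Take a smooth chart which is orthonormal at $c(0)$ and
has $\partial_T$ in the direction of $c'(0)$, write $c$ as a graph $Y=y(T)$,
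extend $y$ to $T>0$, and subtract $y(T)$ from $Y$. If $c$ is smooth, the chart
can be chosen smooth. We fix an adapted chart and put
\[
Z=(\theta,T)\in\R^n .
\]

Let $0<\eps\leq\frac1{20}$. Choose $R_0>0$ such that the closed boxes
\[
\{|u|,|v|,|\theta|\leq R_0\}\subset M\cup\Hor,\qquad
\{|T|,|Y|\leq R_0\}\subset\tilde M
\]
are compact subsets of the two coordinate domains, such that
$|\Omega^2-1|\leq\eps$ and $|\gamma-\mathrm{Id}|\leq\eps$ on the first, and
such that $|E|\leq\eps$ on the second. For $R\leq R_0$ let $U_R$ be the open
set of points of $M$ which lie in both coordinate domains and satisfy
$|u|,|v|,|\theta|,|T|,|Y|<R$. We set $U=U_{R_0}$. Nothing is known about the
shape of $U$. However, for $R<R_0$ and $v_1<0$,
\begin{equation}\label{eq:compact}
U_R\cap\{v\leq v_1\}\ \text{ is relatively compact in }U,
\end{equation}
since it lies in a compact subset of $M$ and the embedding is continuous.

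On $U$ the equality $g=\tilde g$ reads
\begin{equation}\label{eq:iso}
\Omega^2\,du\,dv+|dY|^2+E(dX,dX)=|d\theta-b\,dv|_\gamma^2+dT^2 .
\end{equation}
Both $(v,Z)$ and $(v,Y)$ are local $\mathcal C^1$-diffeomorphisms from $U$ to
$\R^{n+1}$. Indeed, the common kernel of $dv$ and $d\theta$ is spanned by the
null vector $\partial_u$, while the kernel of $dT$ is spacelike. The kernel of
$dY$ is timelike, while $dv$ vanishes on no timelike vector.

A curve in $U$ is called \emph{vertical} if $Y$ is constant on it and it is
parametrized by $v$. Vertical curves are timelike and of class
$\mathcal C^1$. The final part of $c$ is vertical after reparametrization.

\section{Comparison with chords}\label{sec:chord}
We begin with the model case. Consider a timelike curve in the metric
$-du\,dv+|d\theta|^2$, parametrized by $v\in J$, and let $T$ be its proper
time. Then $u'=|Z'|^2$. The squared Lorentzian lengths of the chord and of the
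curve therefore differ by
\[
\big(\Delta u\,\Delta v-|\Delta\theta|^2\big)-(\Delta T)^2
=|J|\int_J\big|Z'-[Z']_J\big|^2\,dv .
\]
This is a version, in null coordinates, of the quantitative triangle
inequality of \cite[Section 6]{LLS21}. It says that the velocity $Z'$ of an
almost maximal curve has small relative oscillation.

In our situation a chord need not be causal, and it is not clear that it lies
in $U$. We deal with both points by an inequality which holds for curves of
any causal character. Use \eqref{eq:iso} and
$2|\theta'||b|\leq\eps|\theta'|^2+\eps^{-1}|b|^2$. We find a constant
$\Lambda\geq1$, depending only on $\eps$ and the bound for $b$, such that every
$\mathcal C^1$-curve in $U$ parametrized by $v$ satisfies
\begin{equation}\label{eq:upper}
u'+\tfrac12|Y'|^2\leq(1+4\eps)|Z'|^2+\Lambda ,
\end{equation}
and every vertical curve also satisfies
\begin{equation}\label{eq:lower}
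u'\geq(1-4\eps)|Z'|^2-\Lambda .
\end{equation}
We set $R_1=R_0/(8\Lambda)$.

\begin{lem}\label{lem:chord}
Let $\sigma:J=[v_1,v_2]\to U_{R_1}$ be a vertical curve. Then, along $\sigma$,
we have $\int_J|Z'|^2\leq4\Lambda R_1$ and
\[
\big[|Z'|^2\big]_J\leq(1+10\eps)\,\big|[Z']_J\big|^2+3\Lambda .
\]
\end{lem}

\begin{proof}
The first bound follows by integrating \eqref{eq:lower}.

Put $Z_0=Z\circ\sigma$. Let $Z_1:J\to\R^n$ be the affine map with the same
boundary values, and let $Z_\tau=(1-\tau)Z_0+\tau Z_1$ for $\tau\in[0,1]$. By
convexity, $\int_J|Z_\tau'|^2\leq4\Lambda R_1$. Call $\tau$ \emph{good} if the
path $v\mapsto(v,Z_\tau(v))$ lifts under $(v,Z)$ to a curve $\sigma_\tau$ in
$U$ with the same two endpoints as $\sigma$. The value $0$ is good. We claim
that all values are good.

Let $\tau$ be good. Along $\sigma_\tau$, the right hand side of
\eqref{eq:upper} has integral at most $6\Lambda R_1$. Integration over
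$[v_1,v]$ and over $[v,v_2]$ gives
\[
u(\sigma(v_2))-6\Lambda R_1\leq u(\sigma_\tau(v))\leq
u(\sigma(v_1))+6\Lambda R_1 .
\]
Integration over $J$ gives $\int_J|Y'|^2\leq16\Lambda R_1$, hence
$|Y|<5\Lambda R_1$ by the Cauchy--Schwarz inequality. Moreover,
$|\theta|,|T|<R_1$ by convexity. Thus $\sigma_\tau$ lies in the set
$A=U_{7\Lambda R_1}\cap\{v\leq v_2\}$, which does not depend on $\tau$.

By \eqref{eq:compact} there is $d>0$ such that, at every point of $A$, the map
$(v,Z)$ has a local inverse defined on a ball of radius $d$. Suppose that
$|Z_{\tau'}-Z_\tau|<d/2$ on $J$. Apply the local inverse at $\sigma_\tau(v)$
to the point $(v,Z_{\tau'}(v))$. The local inverses at nearby points of
$\sigma_\tau$ agree on the intersection of their domains, so this defines a
continuous, hence $\mathcal C^1$, lift. It has the same endpoints as
$\sigma_\tau$. Therefore $\tau'$ is good, and the claim follows in finitely
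many steps.

The increment of $u$ is the same along $\sigma$ and along the lifted chord
$\sigma_1$. Applying \eqref{eq:lower} to $\sigma$ and \eqref{eq:upper} to
$\sigma_1$, we obtain
\[
(1-4\eps)\big[|Z_0'|^2\big]_J-\Lambda\leq
(1+4\eps)\big|[Z_0']_J\big|^2+\Lambda .
\]
Since $\eps\leq\frac1{20}$, the lemma follows.
\end{proof}

\section{Higher integrability}\label{sec:int}
The next lemma is a form of the theorem of Gurov and Reshetnyak \cite{GR76}.
We include the short proof.

\begin{lem}\label{lem:gr}
Let $q\geq1$ and $0<\delta\leq3^{-q}/8$. Let $f$ be a positive continuous
function on a compact interval $J$ such that
$[f^2]_{J'}\leq(1+\delta)[f]_{J'}^2$ for all subintervals $J'$. Then
$[f^q]_J\leq3^{q+1}[f]_J^q$.
\end{lem}

\begin{proof}
Normalize $[f]_J=1$ and let $f^*$ be the dyadic maximal function of $f$ on
$J$. For $\lambda\geq1$ the set $\{f^*>\lambda\}$ is a disjoint union of
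maximal dyadic intervals $J'$, and these satisfy $[f]_{J'}\leq2\lambda$. The
set $J'\cap\{f^*>3\lambda\}$ is a disjoint union of intervals on which the mean
of $f-[f]_{J'}$ exceeds $\lambda$. Hence
\[
\lambda^2\,\big|J'\cap\{f^*>3\lambda\}\big|\leq\int_{J'}(f-[f]_{J'})^2
\leq4\delta\lambda^2|J'| .
\]
By induction, $|\{f^*>3^k\}|\leq(4\delta)^k|J|$. Since $f\leq f^*$, we get
\[
[f^q]_J\leq1+3^q\sum_{k\geq0}(4\delta\,3^q)^k\leq3^{q+1}.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:lq}
Let $q\geq2$ and $\eps\leq3^{-q}/80$. There is a constant $C$ such that every
vertical curve $J\to U_{R_1}$ satisfies
$\int_J|Z'|^q\leq C|J|^{1-q/2}$.
\end{cor}

\begin{proof}
We may assume that $J$ is compact. Put $f=(\Lambda/\eps+|Z'|^2)^{1/2}$. On
every subinterval $J'$, Lemma \ref{lem:chord} and Jensen's inequality give
\[
[f^2]_{J'}\leq(1+10\eps)\big(\Lambda/\eps+|[Z']_{J'}|^2\big)
\leq(1+10\eps)[f]_{J'}^2 .
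\]
The first bound in Lemma \ref{lem:chord} gives $[f]_J\leq C|J|^{-1/2}$. Now
apply Lemma \ref{lem:gr}.
\end{proof}

\section{Collars of the boundary}\label{sec:collar}
A \emph{collar} is a $\mathcal C^1$-map $\Phi:Q=[v_0,0)\times B_\rho\to U$ such
that $(v,Y)\circ\Phi$ is the identity and $\Phi(\cdot,0)$ is the final part of
$c$. Given a collar, we regard $u$ and $Z=(\theta,T)$ as functions of
$(v,Y)\in Q$ and write $\nabla$ for the derivative in $Y$. The derivative
$\partial_vT$ vanishes nowhere and is positive along $c$, so it is positive on
$Q$. Thus $dT$ is positive on future directed causal vectors at all points of
$\Phi(Q)$.

On a slice $\{v=\mathrm{const}\}$ the function $u$ drops out of
\eqref{eq:iso}:
\begin{equation}\label{eq:slice}
|d\theta|_\gamma^2+dT^2=|dY|^2+E(dX,dX).
\end{equation}
So $Z(v,\cdot)$ is almost an isometry between spaces of the same dimension.

\begin{lem}\label{lem:slice}
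For every collar and every $v$, the map $Z(v,\cdot)$ is a $2$-Lipschitz local
diffeomorphism. It has a $2$-Lipschitz right inverse on the ball of radius
$\rho/2$ around $Z(v,0)$, which is also a left inverse on $B_{\rho/4}$.
\end{lem}

\begin{proof}
By \eqref{eq:slice}, we have $\frac12|\xi|\leq|\nabla Z\,\xi|\leq2|\xi|$. A
segment of length less than $\rho/2$ starting at $Z(v,0)$ therefore lifts to a
path of length less than $\rho$ starting at $0$. These lifts define the right
inverse, and its derivative has norm at most $2$. The subset of $B_{\rho/4}$
on which it is a left inverse is open, closed and non-empty.
\end{proof}

\begin{prop}\label{prop:collar}
Let $0<\mu<1$. If $\eps$ is small enough, then there is a collar on which $u$
and $Z$ are H\"older continuous with exponent $\mu$.
\end{prop}

\begin{proof}
Choose $q$ with $1-2(n+1)/q\geq\mu$, and let $\eps\leq3^{-q}/80$. Choose $v_0$
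such that the part of $c$ with $v\geq v_0$ is vertical and lies in
$U_{R_1/4}$. By Corollary \ref{cor:lq}, there is $C_0$ such that
\begin{equation}\label{eq:lq}
\int_{v_0}^{v_2}|Z'|^q\,dv\leq C_0
\end{equation}
for all vertical curves $[v_0,v_2]\to U_{R_1}$ with $v_2\geq v_0/2$. These
curves satisfy $|u'|\leq2|Z'|^2+\Lambda$. By H\"older's inequality we can fix
$v_1\in(v_0/2,0)$ such that, on every such curve with $v_2>v_1$, both $u$ and
$Z$ vary by less than $R_1/4$ on $[v_1,v_2]$.

The part of $c$ over $[v_0,v_1]$ is compact. For small $\rho$, local inverses
of $(v,Y)$ along it define $\Phi$ on $[v_0,v_1]\times B_\rho$, with values in
$U_{R_1/2}$. Continue each vertical curve $\Phi(\cdot,Y)$ as long as possible
in $U_{R_1}$. By the choice of $v_1$ it stays in $U_{3R_1/4}$. By
\eqref{eq:compact} it is therefore defined on all of $[v_0,0)$. Lifts under a
local diffeomorphism depend continuously on the path and the initial point, so
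we have obtained a collar.

Evaluate the bilinear form of \eqref{eq:iso} on the coordinate vectors
$\partial_v$ and $\partial_i=\partial/\partial Y^i$ of $Q$. This gives
\[
\tfrac12\Omega^2\,\partial_iu=\gamma(\partial_v\theta-b,\partial_i\theta)
+\partial_vT\,\partial_iT-E(\partial_vX,\partial_iX).
\]
Since $|\nabla Z|\leq2$, we get $|\nabla u|\leq C(1+|\partial_vZ|)$. Together
with \eqref{eq:lq} and the bound for $\partial_vu$, this shows that $u$ and
$Z$ belong to $W^{1,q/2}$ on the convex set $Q\subset\R^{n+1}$. Morrey's
inequality finishes the proof.
\end{proof}

We fix such a collar and extend $u$ and $Z$ continuously to $v=0$. Then
$u(0,0)=0$ and $Z(0,0)=0$. Put
\[
f(Y)=T(0,Y),\qquad\Psi(Y)=\big(u(0,Y),0,\theta(0,Y)\big)\in\Hor .
\]
The vertical curve over $Y\in B_\rho$, parametrized by $T$, is an exit curve
with endpoint $(f(Y),Y)$. Along it the extension crosses $\Hor$ at $\Psi(Y)$.

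\begin{cor}\label{cor:smooth}
There is a smooth exit curve with endpoint $c(0)$ which converges to $x$.
\end{cor}

\begin{proof}
In the adapted chart, $\Phi(Q)$ is the set
$\{T(v_0,Y)\leq T<f(Y)\}$, and $f$ is $2$-Lipschitz with $f(0)=0$. Take any
smooth curve ending at $c(0)$ with velocity $c'(0)$. Its final part is
timelike and lies in $\Phi(Q)$, apart from the endpoint. Its coordinates
$(v,Y)$ tend to $(0,0)$, because $T(v,0)<0$ for $v<0$. So it converges to $x$.
\end{proof}

\begin{lem}\label{lem:open}
The map $\Psi:B_{\rho/8}\to\Hor$ is injective, and hence open.
\end{lem}

\begin{proof}
Assume that $\Psi(Y_0)=\Psi(Y_1)$ with $Y_0\neq Y_1$. By Lemma
\ref{lem:slice}, the limit $Z(0,\cdot)$ is injective on $B_{\rho/4}$. So we may
assume that $f(Y_0)<f(Y_1)$. Put $\theta_1(v)=\theta(v,Y_1)$. For $v$ close to
$0$, Lemma \ref{lem:slice} provides a $\mathcal C^1$-curve $y(v)$ with
\[
Z(v,y(v))=(\theta_1(v),f(Y_0)),\qquad y(v)\to Y_0 .
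\]
Let $u_0(v)=u(v,y(v))$ and $u_1(v)=u(v,Y_1)$. By assumption, $D=u_1-u_0$ tends
to $0$.

For $v$ close to $0$ we have $T(v,Y_1)>f(Y_0)$. The segment from $Z(v,y(v))$
to $Z(v,Y_1)$ then lifts to a curve on which $v$ and $\theta$ are constant and
$T$ increases. Hence $u$ increases on it, and $D(v)>0$.

Let $F(v,u)=\Omega^{-2}|\theta_1'(v)-b|_\gamma^2$, with the coefficients
evaluated at $(u,v,\theta_1(v))$. The curve $\Phi(v,Y_1)$ is timelike. The
curve $\Phi(v,y(v))$ lies in a level set of $T$ and is spacelike. Therefore
$u_1'\geq F(v,u_1)$ and $u_0'\leq F(v,u_0)$. By (A2),
\[
D'\geq-C\,(1+|\theta_1'|^2)\,D .
\]
Since $|\theta_1'|^2$ is integrable, $D$ stays away from $0$. This
contradiction proves injectivity. Openness follows by invariance of domain.
\end{proof}

\section{Rigidity of null slices}\label{sec:rigid}
We use the following result \cite[Theorem 3.1]{FJM02}. For $n\geq2$ there is a
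constant $C(n)$ such that, for every ball $B\subset\R^n$ and every
$F\in W^{1,2}(B,\R^n)$, there is $P\in SO(n)$ with
\begin{equation}\label{eq:fjm}
\int_B|\nabla F-P|^2\leq C(n)\int_B\operatorname{dist}^2(\nabla F,SO(n)) .
\end{equation}
We measure the regularity of $\tilde g$ in the adapted chart by
\[
\bar\omega(\ell)=\frac1{|B_\ell|}\int_{B_\ell}\ \sup_{|T|\leq3\ell}|E(T,Y)|\,dY .
\]

\begin{prop}\label{prop:estimate}
Let $0<\mu<1$. There is $C$ such that, for all small $|v|$ and $\ell>0$,
\[
|\gamma(0,v,0)-\gamma(0,0,0)|\leq
C\Big(\bar\omega(\ell)+\ell^\mu+\frac{|v|^\mu}{\ell}\Big).
\]
\end{prop}

\begin{proof}
Take the collar of Proposition \ref{prop:collar}, and let $C_1\geq1$ be a
H\"older constant for $u$ and $Z$. We may assume that $C_1|v|^\mu\leq\ell$,
since otherwise the claim follows from the boundedness of $\gamma$. For
$w\in[v,0)$ define the $n\times n$ matrices
\[
G_w=\begin{pmatrix}\gamma(0,w,0)&0\\0&1\end{pmatrix},\qquad
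A_w=[\nabla Z(w,\cdot)]_{B_\ell} .
\]
On $\{w\}\times B_\ell$ we have $|T|\leq3\ell$ and
$|u|+|\theta|\leq C\ell^\mu$. Thus \eqref{eq:slice} and (A2) give
\begin{equation}\label{eq:strain}
\big|\nabla Z^{\top}G_w\nabla Z-\mathrm{Id}\big|\leq Ce,\qquad
e(Y):=\ell^\mu+\sup_{|T|\leq3\ell}|E(T,Y)| .
\end{equation}
The function $e$ is bounded, and its mean on $B_\ell$ is
$\bar e=\ell^\mu+\bar\omega(\ell)$.

By \eqref{eq:strain}, the singular values of $G_w^{1/2}\nabla Z$ differ from
$1$ by at most $Ce$. Its determinant has constant sign. After a reflection, if
necessary, \eqref{eq:fjm} applies to $G_w^{1/2}Z(w,\cdot)$ and yields
\[
\big[|\nabla Z-A_w|^2\big]_{B_\ell}\leq C\,[e^2]_{B_\ell}\leq C\bar e .
\]
We now average the matrix in \eqref{eq:strain} over $B_\ell$. The terms linear
in $\nabla Z-A_w$ have mean zero, so
\begin{equation}\label{eq:mean}
\big|A_w^\top G_wA_w-\mathrm{Id}\big|\leq C\bar e .
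\end{equation}
In particular, $A_w$ and $A_w^{-1}$ are uniformly bounded if $\ell$ is small.

On the other hand, $|Z(v,\cdot)-Z(w,\cdot)|\leq C_1|v|^\mu$. The divergence
theorem gives $|A_v-A_w|\leq C|v|^\mu/\ell$. Comparing \eqref{eq:mean} for $v$
and for $w$, we obtain
\[
|G_v-G_w|\leq C\big(\bar e+|v|^\mu/\ell\big).
\]
It remains to let $w$ tend to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modulus}]
By Corollary \ref{cor:smooth} we may assume that the exit curve and the
adapted chart are smooth. Then
$\bar\omega(\ell)\leq C_2\,\omega(C_2\ell)+C_2\ell$ for some constant $C_2$.
Apply Proposition \ref{prop:estimate} with $\mu=5/6$ and
$\ell=|v|^{1/2}/C_2$.
\end{proof}

\section{Sobolev metrics}\label{sec:sob}
To bound $\bar\omega$ for a Sobolev metric we use a pointwise inequality in the
spirit of \cite{Haj96}. The condition $sp>1$ makes it possible to choose the
weight independent of $T$.

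\begin{lem}\label{lem:sob}
Let $0<s\leq1$, $p<\infty$ and $0<\kappa<s-1/p$. Let
$F\in W^{s,p}(\R\times\R^n)$ be continuous. Then there is a function
$a:\R^n\to[0,\infty]$ of class $L^p$ such that
\[
|F(X)-F(X')|\leq|X-X'|^\kappa\,\big(a(Y)+a(Y')\big)
\]
for all $X=(T,Y)$ and $X'=(T',Y')$ with $0<|X-X'|\leq\frac12$.
\end{lem}

\begin{proof}
For $j\geq0$ let $B^j(X)\subset\R^{n+1}$ be the ball of radius $d=2^{-j}$
around $X$. Let $a_j(Y)$ be the supremum over $T$ of the mean of
$|F(z)-F(z')|$ over $z,z'\in B^j(T,Y)$. By Jensen's inequality,
\[
a_j(Y)^p\leq Cd^{-2(n+1)}\int_{|h|<2d}\int_{\R\times(Y+B_d)}
|F(z+h)-F(z)|^p\,dz\,dh .
\]
Integrate in $Y$ and use $\|F(\cdot+h)-F\|_{L^p}\leq C|h|^s$. This gives
$\|a_j\|_{L^p}^p\leq Cd^{sp-1}$. Hence $a=\sum_j2^{j\kappa}a_j$ is in $L^p$.

The means of $F$ on $B^j(X)$ and on any ball of half the radius inside it
differ by at most $Ca_j(Y)$. Since $F$ is continuous, summation gives
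\[
|F(X)-[F]_{B^j(X)}|\leq C\,2^{-j\kappa}a(Y).
\]
Choose $j$ with $2^{-j-2}<|X-X'|\leq2^{-j-1}$. Then
$B^{j+1}(X')\subset B^j(X)$, and the claim follows after multiplying $a$ by a
constant.
\end{proof}

\section{Rough points}\label{sec:rough}

\begin{proof}[Proof of Proposition \ref{prop:rough}]
Since $b$ is bounded and Lipschitz in $\theta$, exactly one integral curve of
$K$ ends at $x$. Its affine parameter $\lambda<0$, normalized to vanish at
$x$, satisfies $d\lambda=\Omega^2dv$. Let $h(\lambda)$ be a primitive of
\[
\tr\chi=K\big(\log\sqrt{\det\gamma}\big)+\Omega^{-2}\partial_Ab^A .
\]
The Raychaudhuri equation says that $-h''=m:=|\chi|^2+\Ric(K,K)\geq0$.

Assume that $x$ is not rough. Along the curve, $\theta$ differs from its limit
by $O(|v|)$. By (A2) we get $|h(\lambda)-h(0)|\leq C|\lambda|^\kappa$ for some
$\kappa\in(0,1)$. Let $\psi\geq0$ be a test function on $(-3,0)$ equal to $1$
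on $[-2,-1]$. Two integrations by parts give, for small $t>0$,
\[
\int_{-2t}^{-t}m\,d\lambda\leq
-\frac1{t^2}\int\psi''(\lambda/t)\,\big(h(\lambda)-h(0)\big)\,d\lambda
\leq Ct^{\kappa-1}.
\]
For $1<q<2/(2-\kappa)$, H\"older's inequality yields
$\int_{-2t}^{-t}m^{q/2}\leq Ct^{1-q+\kappa q/2}$, with a positive exponent.
Summing over dyadic $t$ shows that $m^{1/2}\in L^q$, contrary to the
hypothesis.
\end{proof}

In spherical symmetry a single ray suffices. For a metric
$g=-\Omega^2du\,dv+r^2g_{S^2}$, a scalar field $\phi$ and a constant charge
$\mathbf e$, the Einstein--Maxwell--scalar field equations imply
\cite[Section 2]{LO19a}
\begin{gather}
\partial_u\partial_v(r^2)=-\tfrac12\Omega^2\,(1-\mathbf e^2/r^2),
\label{eq:r}\\
\partial_u(r\partial_v\phi)=-\partial_vr\,\partial_u\phi,\qquad
\partial_v(r\partial_u\phi)=-\partial_ur\,\partial_v\phi,\label{eq:phi}\\
\partial_u\partial_v\log\Omega=-\partial_u\phi\,\partial_v\phi
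+\frac{\partial_ur\,\partial_vr}{r^2}+\frac{\Omega^2}{4r^2}
-\frac{\Omega^2\mathbf e^2}{2r^4},\label{eq:omega}
\end{gather}
as well as $\Ric(K,K)=2(K\phi)^2$ and $K(Kr)=-r(K\phi)^2$.

\begin{lem}\label{lem:sph}
Let such a solution satisfy \textup{(A1)}. Assume that, for one $u_0\in I$ and
near $v=0$, the function $\partial_v\phi(u_0,\cdot)$ is in $L^1$ but not in
$L^q$ for any $q>1$. Then \textup{(A2)} holds and all points of $\Hor$ are
rough.
\end{lem}

\begin{proof}
We work on $I'\times[-\frac12,0)$, where $I'\subset I$ is a compact interval
containing $u_0$. By \eqref{eq:r}, the derivative $\partial_ur$ is bounded, and
the functions $r^2(u,\cdot)-r^2(u_0,\cdot)$ are uniformly Lipschitz. The
function $r(u_0,\cdot)$ is bounded and concave in the affine parameter, so its
derivative is integrable. Hence $k(v)=\sup_{I'}|\partial_vr|$ is integrable.

Put $P(v)=\sup_{I'}|\partial_u\phi|$ and $N(v)=\sup_{I'}|\partial_v\phi|$. By
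\eqref{eq:phi},
\[
N(v)\leq C|\partial_v\phi(u_0,v)|+Ck(v)P(v),\qquad
P(v)\leq C+C\int_{-1/2}^vN .
\]
By Gronwall's inequality, $P$ is bounded and $N$ is integrable. Then
\eqref{eq:omega} bounds $\partial_u\log\Omega$, and (A2) follows.

By Proposition \ref{prop:rough}, the points of $\Hor$ with $u=u_0$ are rough.
Since $r^2(u,\cdot)-r^2(u_0,\cdot)$ is Lipschitz, so are all the others.
\end{proof}

\section{Bifurcate boundaries}\label{sec:corner}
In this section $I=(-1,0)$ and $S$ is compact. We assume that (A1) holds on
all of $\overline M=(-1,0]^2\times S$, including the surface $u=v=0$. We do not
need (A2).

\begin{prop}\label{prop:corner}
Every future extension of $M$ contains a future directed exit curve along
which exactly one of the functions $u,v$ tends to $0$.
\end{prop}

\begin{proof}
Along a future directed timelike curve, $u$ and $v$ increase and
\begin{equation}\label{eq:angular}
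|\theta'|_\gamma\leq|b|_\gamma\,v'+\Omega\sqrt{u'v'}\leq C(u'+v') .
\end{equation}
So a future directed exit curve $c$ converges to a point
$x\in\overline M\setminus M$. Suppose that the proposition fails. Then
$u=v=0$ at $x$. We set up the notation of Section \ref{sec:not} at $x$, now
with $u<0$ on $U$. Inequality \eqref{eq:lower} and Lemma \ref{lem:slice} remain
valid, and \eqref{eq:compact} holds for subsets on which $u$ is also bounded
away from $0$.

Consider a vertical curve starting in $U_{R_1}$. Since $u$ increases and stays
negative, \eqref{eq:lower} gives $\int|Z'|^2\leq4\Lambda R_1$. So the curve
stays in $U_{3\Lambda R_1}$ and can be continued until $u$ or $v$ tends to $0$.
Parametrized by $T$, it is then an exit curve. By our supposition, both $u$
and $v$ tend to $0$ along it. The vertical curves close to $c$ thus form a
collar on which $u(v,Y)$ increases to $0$ for every $Y$. By Dini's theorem,
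the convergence is uniform on $B_{\rho/4}$.

Let $W$ be the continuous vector field on the collar defined by $dv(W)=1$,
$d\theta(W)=b$ and $dT(W)=0$. Take a maximal integral curve of $W$ starting at
$(v_1,0)$. Along it $Z$ varies by at most $C|v_1|$, and the oscillation of
$Z(\cdot,0)$ on $[v_1,0)$ tends to $0$ with $v_1$. If $|v_1|$ is small, Lemma
\ref{lem:slice} shows that this curve stays over $B_{\rho/8}$, and so it is
defined on $[v_1,0)$. The field $W$ is tangent to the level sets of $T$, hence
\[
0<g(W,W)=-\Omega^2\,du(W).
\]
Thus $u\leq u(v_1,0)<0$ along the whole curve. This contradicts the uniform
convergence of $u$ to $0$.
\end{proof}

\section{Final arguments}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A locally $\alpha$-H\"older metric is of class $W^{s,p}_{\loc}$ for
$s=\alpha/2$ and $p=4/\alpha$. So it suffices to consider an extension of class
$\mathcal C^0\cap W^{s,p}_{\loc}$ with $sp>1$ and $p<\infty$. Assume that it
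crosses $\Hor$. By Corollary \ref{cor:smooth} we may work in a smooth adapted
chart. Take a collar as in Proposition \ref{prop:collar}. Apply Lemma
\ref{lem:sob} to the coefficients of $\tilde g$, multiplied by a cutoff
function equal to $1$ on $\{|T|,|Y|\leq R_0\}$. We obtain $\kappa>0$ and
$a\in L^p(\R^n)$.

By Lemma \ref{lem:open}, there is a non-empty open subset of $B_{\rho/8}$ which
$\Psi$ maps to rough points. In this subset choose a Lebesgue point $Y_*$ of
$a$ with $a(Y_*)<\infty$. The extension crosses $\Hor$ at the rough point
$\Psi(Y_*)$ along the vertical curve over $Y_*$, whose endpoint is
$X_*=(f(Y_*),Y_*)$.

Make an affine change of the chart which moves $X_*$ to the origin, preserves
the direction of $\partial_T$, and brings $\tilde g(X_*)$ to Minkowski form.
The new chart is adapted to this vertical curve, and its spatial coordinates
are linear functions of $Y-Y_*$. Lemma \ref{lem:sob} therefore gives, in the
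new chart,
\[
\bar\omega(\ell)\leq C\ell^\kappa\big(a(Y_*)+[a]_{Y_*+B_{C\ell}}\big)
\leq C\ell^\kappa .
\]
Proposition \ref{prop:estimate}, with $\mu=5/6$ and $\ell=|v|^{1/2}$, now shows
that $\Psi(Y_*)$ is not rough. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:luk}]
We use the following properties of the solutions in \cite{Luk18}. They are
defined on $[-\delta,0)^2\times S^2$, and the metric extends continuously to
$\{u=0\}\cup\{v=0\}$. Choose the angular coordinates constant along the
generators of $\{v=\mathrm{const}\}$, so that $g$ has the form
\eqref{eq:metric}. Then, on $\{u\leq u_1\}$ for every $u_1<0$, condition (A2)
holds, and the Ricci coefficients $\underline\chi,\underline\omega,\eta$, the
angular derivative $\nabla\eta$ and the Gauss curvature of the spheres are
bounded. The same statements hold with $u$ and $v$ exchanged.

In vacuum, the null structure equations express $\nabla_3\chi$, the derivative
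of $\chi$ in the direction of $\partial_u$, as a linear expression in $\chi$
with coefficients $\underline\chi,\underline\omega$, plus terms involving only
$\eta$, $\nabla\eta$ and the Gauss curvature. Hence
$|\partial_u\log(1+|\chi|^2)|\leq C$ on $\{u\leq u_1\}$. The assumption on the
initial shear gives
\[
1+|\chi|(u,v,\theta)\geq C^{-1}c_0(\theta)\,|v|^{-1}|\log|v||^{-k}
\]
for $u\leq u_1$ and small $|v|$. By Proposition \ref{prop:rough}, all points
of $\{v=0,\ u<0\}$ with $c_0(\theta)>0$ are rough, and they form an open dense
subset. The same argument applies to $\{u=0,\ v<0\}$.

By Proposition \ref{prop:corner} and \eqref{eq:angular}, a future extension
crosses one of these two hypersurfaces. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lo}]
We use the following results of \cite[Section 5]{LO19a} and \cite{LO19b}.
Along each Cauchy horizon, without its future end sphere, (A1) holds for a
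null coordinate $v=-e^{-2\kappa_-v_*}$. Here $\kappa_->0$, and $v_*$ is a
coordinate of Eddington--Finkelstein type. On the rays transversal to the
horizon and close to timelike infinity, one has
$|\partial_{v_*}\phi|\leq Cv_*^{-\nu}$ with $\nu>1$. For generic data there is
such a ray on which
\[
\int^\infty v_*^{N}\,(\partial_{v_*}\phi)^2\,dv_*=\infty
\qquad\text{for some }N<\infty .
\]

The upper bound says that $\partial_v\phi\in L^1(dv)$ on this ray. If
$\partial_v\phi$ were in $L^q(dv)$ for some $q\in(1,2]$, then
$e^{2\kappa_-(q-1)v_*}|\partial_{v_*}\phi|^q$ would be integrable in $v_*$.
Since $\partial_{v_*}\phi$ is bounded, this would contradict the lower bound.
So Lemma \ref{lem:sph} applies along every compact part of the horizon, and
Theorem \ref{thm:main} gives the first statement.

For data close to Reissner--Nordstr\"om, the future boundary of the interior
consists of the two Cauchy horizons and their common bifurcation sphere, and
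$\Omega$ and $r$ extend to it as positive continuous functions in suitable
null coordinates \cite{Daf14,LO19a}. By Proposition \ref{prop:corner}, a future
extension of the interior crosses one of the horizons away from the
bifurcation sphere. Hence the second statement follows from the first.
\end{proof}

\end{document}
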